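\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\RE}{\mathbb R}
\newcommand{\CX}{\mathbb C}
\newcommand{\OCP}{\overline{\CX P^2}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wg}{\widetilde g}
\newcommand{\wD}{\widetilde D}
\newcommand{\Vol}{\operatorname{Vol}}
\numberwithin{equation}{section}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}

\begin{document}

\title[Gluing in the presence of obstructions]{Gluing anti-self-dual spaces in the presence of obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Summary}
An oriented Riemannian $4$-manifold is anti-self-dual (ASD) if the self-dual half $W^+$ of its Weyl tensor vanishes. This equation is conformally invariant, and the most flexible way of solving it is by gluing. Donaldson and Friedman \cite{DF}, and Floer \cite{Fl} for sums of copies of $\OCP$, showed that a connected sum of compact ASD manifolds is ASD when certain finite-dimensional obstruction spaces vanish. LeBrun and Singer \cite{LS} allowed $\mathbb Z_2$-orbifold points.

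Kovalev and Singer \cite{KS} extended the theory to $b$-manifolds $X_1$, $X_2$, that is, manifolds with asymptotically cylindrical ends, joined along a common end $Y$. Their main result \cite[Theorem A]{KS} reduces the ASD equations on $X_1\cup_YX_2$ to the vanishing of a map into an obstruction space $H=H_1^{2,+}\oplus H_2^{2,-}$. It therefore yields a solution when $H=0$. Ache and Viaclovsky \cite{AV} later analysed the indicial roots of the problem and repaired a step in the argument. The vanishing of $H$ is known only under further geometric hypotheses (see \cite[\S8]{KS} and \cite{GG}), and it fails for the K3 surface.

In this paper we prove an existence theorem which has no vanishing hypothesis. Theorem~\ref{A} says that
\[
(X_1\cup_YX_2)\,\sharp\,N\OCP\quad\text{carries an unobstructed ASD $b$-metric for every }N\ge\dim H .
\]
The case $N=\dim H=0$ is the existence statement of \cite{KS}. The idea of cancelling obstructions with copies of $\OCP$ is not new. Donaldson and Friedman used it to put ASD metrics on $mK3\,\sharp\,N\OCP$ for $N\ge 2m+1$, and it is essential in the work of Taubes \cite{T1,T2}. What is new is a bound on $N$ which holds for all ASD $b$-manifolds, with any prescribed exponential rate of decay on the remaining ends.

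The freedom to prescribe the decay leads to results about metrics which are far from ASD. Taubes \cite{T1} proved that for every closed oriented $4$-manifold $M$, the sum $M\sharp N\OCP$ is ASD for large $N$. We give an independent proof, and show in Theorem~\ref{C} that there is a universal constant $C$ such that
\[
|\sec|\le1,\quad \operatorname{inj}\ge1,\quad N\ge C\Vol(M)\quad\Longrightarrow\quad M\sharp N\OCP\text{ carries an ASD metric.}
\]
Linear growth in the volume is optimal, and we know of no earlier general bound of this kind. The construction is local. It applies to every complete manifold of bounded geometry, and changes the given metric arbitrarily little outside small balls (Theorem~\ref{B}). On a $b$-manifold which is ASD near infinity, finitely many summands suffice (Theorem~\ref{D}). This strengthens \cite[Theorem G]{KS}, where the ends are conformally flat and the proof is sketched.

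Our results concern existence. We do not describe all nearby solutions, we do not treat the hermitian problem of \cite{KS}, and we have not computed the constant $C$.

\subsection{Strategy}
From a distance, a small copy of $\OCP$ attached at $p$ acts on the linearized equations as a point source $(\omega\otimes\omega)_0\,\delta_p$. The self-dual form $\omega$ records its size and the way in which it is attached. We look for sources whose total pairing with $H$ is zero, and whose variations pair non-degenerately with $H$. These conditions are in the spirit of \cite{DF,T1,T2}, and are parallel to those of Arezzo and Pacard \cite{AP} in K\"ahler geometry. An algebraic argument shows that $\dim H$ sources are enough. An approximate right inverse for the linearization is then assembled with cut-off functions, in the manner of \cite[Chapter 7]{DK}.

Applied to $\RE^4$, this produces an ASD space $Z=\RE^4\sharp3\OCP$ with two special properties. Its metric approaches the Euclidean one faster than $r^{-2}$, and the linearized equations on $Z$ can be solved with decay $r^{-\tau}$ for some $\tau>2$. We place a small copy of $Z$ at every point of a fine net in $M$. Cutting off the solution belonging to one copy at $R$ times the mesh costs $R^{-\tau-2}$, and about $R^4$ copies contribute at each point. The total error $R^{2-\tau}$ is small. Thus the linearization has a right inverse whose norm does not depend on the global geometry of $M$.

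\subsection{Contents}
The paper is arranged as follows.
\begin{quote}
\S2: Norms, the ASD equations, $b$-manifolds and their obstruction spaces.

\S3: The Burns metric, and the choice of the points at which it is attached.

\S4: The approximate solution and its linear theory.

\S5: The perturbation to an exact solution, and regularity.

\S6: The gluing theorem and the space $Z$.

\S7: Existence theorems for arbitrary $4$-manifolds.
\end{quote}

\section{The anti-self-duality equations on $b$-manifolds}

\subsection{The equations}
Let $(M,g)$ be an oriented Riemannian $4$-manifold. Let $E^1$ be the bundle of symmetric endomorphisms of $TM$; we use $g$ to identify these with symmetric $2$-tensors. Let $E^2$ be the bundle of $(3,1)$-tensors with the symmetries of $W^+$; using $g$, these are the trace-free quadratic forms on $\Lambda^+$. If $g_h=g(1+h)$ is another metric, we identify its bundles with those of $g$ by the isometry $(1+h)^{1/2}$. Then $W^+(g_h)$ becomes a section
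\[
F(h)=W^+(g)+Dh+Q(h)
\]
of $E^2$, where $D=D_g$ is linear and $Q$ vanishes to second order. The map $F$, the pairing $\langle f,\psi\rangle=\int(f,\psi)$ on $E^2$, and the equation $D^*\psi=0$ depend only on the conformal class of $g$.

We recall the following from \cite[\S3]{KS}. The expression $F(h)$ is analytic in the $2$-jet of $h$ and affine in the second derivatives. If $L\xi$ is the trace-free part of $\mathcal L_\xi g$, then $(D,L^*)$ is elliptic on trace-free tensors. In particular $DD^*$ is elliptic. By naturality of $W^+$, for a function $\phi$ and a vector field $\xi$,
\begin{equation}\label{nat}
D(\phi g+\mathcal L_\xi g)\ \text{ is bilinear in }(\phi,\xi,\nabla\xi)\text{ and }(W^+,\nabla W^+).
\end{equation}

\subsection{Norms}
A complete metric has \emph{bounded geometry} if its injectivity radius is positive and each covariant derivative of its curvature is bounded. A \emph{weight} is a positive function $w$ which varies by a bounded factor on unit balls. Fix $\alpha\in(0,1)$, and write $|\cdot|_k$ for the $C^{k,\alpha}$ norm on the unit ball about a variable point. The space $wC^{k,\alpha}$ has norm $\sup w^{-1}|\cdot|_k$, and $wC^\infty$ is the intersection of these spaces.

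Suppose that the arguments of $F$ stay bounded in $C^{k+2,\alpha}$ and define metrics uniformly equivalent to $g$. Then Taylor's theorem gives the local estimates
\begin{align}
|Q(h)-Q(h')|_k&\le C(|h|_{k+2}+|h'|_{k+2})\,|h-h'|_{k+2},\label{Q}\\
|F(h+h')-F(h)-F(h')+F(0)|_k&\le C|h|_{k+2}|h'|_{k+2},\label{cross}\\
|(D_{g_h}-D_g)h'|_k&\le C|h|_{k+2}|h'|_{k+2}.\label{DD}
\end{align}

\subsubsection{Conventions}
To work \emph{at scale $s$}, where $s$ is a positive function, is to compute all norms with $s^{-2}g$. This leaves the pointwise norm of $E^1$ unchanged and multiplies that of $E^2$ by $s^2$. Differences of metrics are measured as sections of $E^1$.

We write $O(w)$ for a section bounded in $wC^{k,\alpha}$. For metrics and their curvatures this is meant for every $k$. In the construction of right inverses, unless we say otherwise, $k=2$ for $E^1$ and $k=0$ for $E^2$. If $s\le Cs'$, a bound $O(w)$ at scale $s'$ implies the same bound at scale $s$. For sections of $E^2$ it implies the bound $O((s/s')^2w)$.

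Throughout, $g_0$ is the Euclidean metric. We fix a smooth $\chi:\RE\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\subsection{Obstruction spaces}
By a \emph{$b$-manifold} $(X,g)$ we mean the interior of a compact oriented $4$-manifold, whose boundary may be empty, with a metric satisfying
\[
g-(dt^2+g_Y)\in e^{-\mu t}C^\infty
\]
on each end $[0,\infty)\times Y$, for some $\mu>0$. The metrics of \cite{KS} are in addition polyhomogeneous. For ASD metrics this is only a choice of gauge, by Lemma~\ref{phg}.

Consider a smooth weight $w$ which equals $e^{-\delta t}$ far out on each end, up to a constant factor, with $\delta\in\RE$ depending on the end. Call $w$ \emph{admissible} if each $\delta$ avoids the discrete set of critical exponents of $DD^*$ on the limiting cylinder. We use the following standard facts \cite{LM,MP,Me}. For admissible $w$, the operator
\[
DD^*:wC^{k+4,\alpha}\to wC^{k,\alpha}
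\]
is Fredholm, with kernel independent of $k$. Its range is the annihilator of the finite-dimensional space $\mathcal N$ of solutions of $DD^*\psi=0$ with $w|\psi|$ bounded. For $\psi\in\mathcal N$, the section $w\psi$ decays exponentially with all derivatives.

The \emph{obstruction space} is
\[
H(X,w)=\{\psi:\ D^*\psi=0,\ w|\psi|\text{ is bounded}\}\subset\mathcal N.
\]
If $w'\le Cw$ then $H(X,w)\subset H(X,w')$. For closed $X$ we recover the usual space $H^2=\ker D^*$, and $X$ is \emph{unobstructed} if it vanishes.

\begin{lemma}\label{fred}
Let $w$ be admissible and let $\psi_1,\dots,\psi_n$ be a basis of $H(X,w)$. There are $f_1,\dots,f_n\in C_c^\infty(E^2)$ and a linear map $P_X$, bounded from $wC^{k,\alpha}$ to $wC^{k+2,\alpha}$ for every $k$, such that
\[
DP_Xf=f-\sum_m\langle f,\psi_m\rangle f_m .
\]
If $D(wC^{2,\alpha})$ contains $C_c^\infty(E^2)$, then $H(X,w)=0$.
\end{lemma}

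\begin{proof}
Choose the $f_m$ dual to the $\psi_m$, and let $f'$ be the right-hand side above. Thus $f'$ annihilates $H(X,w)$. The image of the map $C_c^\infty(E^1)\to\mathcal N^*$, $h\mapsto\langle Dh,\cdot\rangle$, is exactly the annihilator of $H(X,w)$. So there is $h_c$, linear in $f$ and lying in a fixed finite-dimensional subspace of $C_c^\infty$, such that $f'-Dh_c$ annihilates $\mathcal N$. Put $P_Xf=h_c+D^*\mathcal G(f'-Dh_c)$, where $\mathcal G$ inverts $DD^*$ on its range. The last assertion holds because $\langle Dh,\psi\rangle=0$ for $h\in wC^{2,\alpha}$ and $\psi\in H(X,w)$.
\end{proof}

\subsection{The join}\label{join}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be ASD $b$-manifolds. Let $Y$ be a union of boundary components which occurs in both, with the same limiting metric and opposite orientations. We allow $Y$, and also $X_2$, to be empty. Let $t_j\to+\infty$ be the cylindrical coordinate of $X_j$ on the ends $Y$.

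Choose admissible weights $w_j$ with $w_1=e^{-\delta t_1}$ and $w_2=e^{\delta t_2}$ far out on these ends, where $0<\delta<\mu$. On all other ends let $w_j$ decay, at any admissible rate. Put
\begin{equation}\label{H}
H=H(X_1,w_1)\oplus H(X_2,w_2),
\end{equation}
regarded as a space of sections over $X_1\sqcup X_2$. For small $\delta$ this is the space $H^{2,+}_1\oplus H^{2,-}_2$ of \cite[\S6.1]{KS}.

The join $X_\rho$ is obtained by discarding the sets $\{t_j>\rho\}$ and identifying the new boundaries, so that $t_1+t_2=2\rho$ on the neck. The metric $g_\rho$ is obtained by cutting off $g_j-(dt_j^2+g_Y)$ in $\{\rho-2\le t_j\le\rho-1\}$. With $\lambda_1=1$ and $\lambda_2=e^{-2\delta\rho}$, the functions $\lambda_jw_j$ fit together to give a weight $w$ on $X_\rho$. Uniformly in $\rho$,
\begin{equation}\label{neckerr}
w\le C,\qquad W^+(g_\rho)=O(e^{-(\mu-\delta)\rho}w).
\end{equation}

\section{Copies of $\OCP$}

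\subsection{The Burns metric}
Normalize the norm on $\Lambda^+\RE^4$ so that the K\"ahler forms of $g_0$ have length $1$. For $\omega\in\Lambda^+\RE^4$ and $r=|x|$ put
\[
K_\omega=|\omega|^2r^{-2}(g_0-dr^2)-r^{-4}(\iota_x\omega)^2,\qquad g_\omega=g_0+K_\omega .
\]
The tensor $K_\omega$ is quadratic in $\omega$. We denote its derivative at $\omega$ in the direction $\eta$ by $\dot K_\eta$.

If $|\omega|=1$, then $g_\omega$ is the K\"ahler metric with potential $r^2+\log r^2$ for the complex structure defined by $\omega$. This is the Burns metric \cite{Le}. It extends to an ASD metric on the blow-up $B_\omega\cong\RE^4\sharp\OCP$ of the origin, and $(1+r^2)^{-2}g_\omega$ is the Fubini--Study metric on the complement of a point $q\in\OCP$. For $\ell>0$, the space $B_{\ell\omega}$ is $B_\omega$ with lengths multiplied by $\ell$.

Fix $a\in(0,1)$ such that the exponents $2+a$ and $a-2$ are non-critical for the round cylinder $\RE\times S^3$.

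\begin{lemma}\label{burns}
Fix $\omega\ne0$, and work on $B_{\ell\omega}$ at scale $s=(\ell^2+r^2)^{1/2}$. The following hold with constants independent of $\ell$.
\begin{enumerate}
\item[(i)] $D$ has a bounded right inverse $(\ell/s)^{2+a}C^{0,\alpha}\to(\ell/s)^2C^{2,\alpha}$.
\item[(ii)] There are smooth sections $j(\eta)=O((\ell/s)^2|\eta|)$, linear in $\eta\in\Lambda^+$, with $Dj(\eta)=0$ and with $j(\eta)=\ell^2\dot K_\eta$ for $r\ge\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$.

(i) By Lemma~\ref{fred} it is enough to solve $Dh=f_m$ with $h=O(s^{-2})$, for finitely many $f_m\in C_c^\infty$. The Fubini--Study metric is unobstructed \cite[\S8.2]{KS}, so there is a smooth solution $h$ on $\OCP$. Every $1$-jet of a symmetric tensor at $q$ is the $1$-jet of a Lie derivative of the metric. By \eqref{nat} we may subtract such a Lie derivative, and so assume that $h$ vanishes to second order at $q$. The distance to $q$ is comparable to $s^{-1}$, so $h=O(s^{-2})$.

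(ii) We have $g_{\omega+t\eta}=c_tA_t^*g_\omega$, where the $c_t$ are constants and the $A_t$ are linear conformal maps. Hence $\dot K_\eta=\dot c\,g_\omega+\mathcal L_\xi g_\omega$ for a linear vector field $\xi$, and $\dot c$ and $\xi$ may be chosen linear in $\eta$. Replace $\xi$ by $\chi(2r)\xi$ and use \eqref{nat}.
\end{proof}

\begin{lemma}\label{green}
We have $D_{g_0}K_\omega=0$ away from the origin. Moreover there is a constant $c\ne0$ with the following property. Let $g$ be a metric on a ball, written in normal coordinates, and let $\psi$ be a smooth solution of $D^*\psi=0$. Let $G$ be smooth away from the origin and zero near the boundary, with $G=K_\omega+O(r^{-1})$ at scale $r$. Then, integrating over the punctured ball,
\[
\langle DG,\psi\rangle=-c\,\psi(0)(\omega,\omega).
\]
If instead $G=\dot K_\eta+O(r^{-1})$, the integral is $-2c\,\psi(0)(\omega,\eta)$.
\end{lemma}

\begin{proof}
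Let $|\omega|=1$. On a K\"ahler surface, $W^+$ is a fixed non-zero multiple of the scalar curvature times $(\omega\otimes\omega)_0$. So $D_{g_0}$ maps the variation of $g_0$ with K\"ahler potential $\phi$ to a fixed non-zero multiple of $(\Delta^2\phi)(\omega\otimes\omega)_0$. This identity between constant-coefficient operators holds also for distributions. Since $\Delta^2\log r^2=-16\pi^2\delta_0$, we obtain
\begin{equation}\label{delta}
\langle D_{g_0}K_\omega,\psi'\rangle=c\,\psi'(0)(\omega,\omega)
\end{equation}
for all test sections $\psi'$, with $c\neq0$. By homogeneity this holds for every $\omega$.

It follows from \eqref{DD} that $|DG|_g\le Cr^{-3}$, which is integrable. Hence
\[
\langle DG,\psi\rangle=\lim_{\sigma\to0}\int\bigl(G,D^*(\chi(r/\sigma)\psi)\bigr).
\]
The integrand is supported in $\sigma\le r\le2\sigma$. After rescaling, the limit is the Euclidean integral $\int(K_\omega,D_{g_0}^*(\chi(r)\psi(0)))$. As $D_{g_0}^*$ kills constants, we may replace $\chi$ by $\chi-1$ and apply \eqref{delta}. The last statement follows in the same way from the polarized form of \eqref{delta}.
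\end{proof}

\subsection{Balanced configurations}\label{bal}
Let $H$ be a finite-dimensional space of smooth sections of $E^2$. Given points $p_1,\dots,p_N$, define
\[
\Phi:\bigoplus_i\Lambda^+_{p_i}\to H^*,\qquad \Phi(\omega)(\psi)=\sum_i\psi(p_i)(\omega_i,\omega_i).
\]
A zero $\omega$ of $\Phi$ is \emph{regular} if $d\Phi_\omega$ is onto. Equivalently, the only $\psi\in H$ with $\psi(p_i)\omega_i=0$ for all $i$ is $\psi=0$. A \emph{balanced configuration} of size $N$ is a regular zero for which the $p_i$ are distinct and the $\omega_i$ are non-zero. Up to rescaling the $\omega_i$, this notion is conformally invariant.

\begin{propn}\label{config}
There are balanced configurations of every size $N\ge\dim H$.
\end{propn}

\begin{proof}
It suffices to find a regular zero of size at most $\dim H$, allowing repeated points and vanishing $\omega_i$. Indeed, we may pad it with zero vectors to reach size $N$. We then move the points slightly apart and replace the zero vectors by small non-zero ones. By the implicit function theorem, a small change in the other vectors restores the equation $\Phi=0$.

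We use induction on $\dim H$, the case $H=0$ being trivial. Choose $p$ such that the space $I=\{\psi(p):\psi\in H\}$ has dimension $m\ge1$. We claim that $I$ has a regular zero consisting of at most $m$ vectors at $p$.

If $m\ge3$, take an orthonormal basis of $\Lambda^+_p$. This is a zero because the forms in $I$ are trace-free, and it is clearly regular.

If $m=2$, choose a non-zero trace-free symmetric $A$ orthogonal to $I$. After changing its sign if necessary, its least eigenvalue $\lambda$ is simple. Then $A-\lambda=\omega_1\otimes\omega_1+\omega_2\otimes\omega_2$ with $\omega_1,\omega_2$ independent, and this tensor is orthogonal to $I$. The zero $(\omega_1,\omega_2)$ is regular, because a trace-free form of rank at most $1$ vanishes.

If $m=1$, a generator of $I$ is indefinite, so it has a null vector outside its kernel. This proves the claim.

Now let $H'=\{\psi\in H:\psi(p)=0\}$. By induction $H'$ has a regular zero $\omega'$ of size at most $\dim H-m$. The element $\Phi(t\omega')$ of $H^*$ annihilates $H'$, so it lies in $I^*$, and it is $O(t^2)$. For small $t>0$ it can be cancelled by a small change in the vectors at $p$. The resulting zero is regular: the conditions at $p$ force $\psi\in H'$, and the remaining ones then force $\psi=0$.
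\end{proof}

\section{Linear theory on $X_\rho\sharp N\OCP$}\label{lin}

\subsection{Notation}
We keep the notation of \S\ref{join}, and fix a balanced configuration $(p_i,\omega_i)$ for the space \eqref{H}. Multiply the $g_j$ by a function which is a large constant near the $p_i$ and $1$ outside a compact set. We may then assume that the balls $B(p_i,5)$ are disjoint and carry oriented normal coordinates. We may also assume that $w_j=1$ on these balls.

Let $r$ be the distance to $p_i$ on $B(p_i,3)$. Extend it smoothly, with values in $[3,4]$, so that $r=4$ outside the $B(p_i,5)$. Put
\[
\ve=\rho^{-1},\qquad \ell=\ve w^{1/2},\qquad w_*=wr^{a-2}.
\]
The function $\ell$ is at most $C\ve$. It is constant near each $p_i$, where it will be the size of the summand. All constants in this section are independent of $\rho$, which is large.

\subsection{The punctured join}
\begin{lemma}\label{neck}
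Work on $X_\rho\setminus\{p_i\}$ with the metric $g_\rho$, at scale $r$. There are linear maps
\[
\Pi:w_*C^{0,\alpha}\to H^*,\qquad P_0:w_*C^{k,\alpha}\to w_*C^{k+2,\alpha},
\]
uniformly bounded for each $k$, such that $\|DP_0f-f\|\le C_k\rho^{-1}\|f\|$ in $w_*C^{k,\alpha}$ whenever $\Pi f=0$. If $f$ is supported in $B(p_i,3)$, then $(\Pi f)(\psi)=w(p_i)^{-1}\langle f,\psi\rangle$.
\end{lemma}

\begin{proof}
With the metric $r^{-2}g_j$, the space $X_j^*=X_j\setminus\{p_i\}$ is a $b$-manifold, and $w_jr^{a-2}$ is an admissible weight. An element $\psi$ of its obstruction space satisfies $|\psi|_{g_j}\le Cr^{-a}$ near $p_i$. Multiplying a test section by $\chi(r/\sigma)$ changes the weak form of the equation $D^*\psi=0$ by $O(\sigma^{2-a})$. So this equation holds across $p_i$, and $\psi$ is smooth there. Thus $H(X_j^*,w_jr^{a-2})=H(X_j,w_j)$.

Split $f=f^{(1)}+f^{(2)}$ by a cut-off function, with $f^{(j)}$ supported in $\{t_j\le\rho+1\}\subset X_j^*$. Define
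\[
(\Pi f)(\psi_1,\psi_2)=\sum_j\lambda_j^{-1}\langle f^{(j)},\psi_j\rangle,\qquad P_0f=\sum_j\gamma_jP_{X_j^*}f^{(j)}.
\]
Here $\gamma_j$ falls from $1$ to $0$ as $t_j$ goes from $\rho+1$ to $3\rho/2$, and its derivatives are $O(\rho^{-1})$. On its support we have $w=\lambda_jw_j$ and $g_\rho-g_j=O(e^{-\mu\rho/2})$. If $\Pi f=0$, then $D_{g_j}P_{X_j^*}f^{(j)}=f^{(j)}$ by Lemma~\ref{fred}. The estimate now follows from \eqref{DD} and the bound on the derivatives of $\gamma_j$.
\end{proof}

\subsection{The approximate solution}
Let $G_0=\sum_iw(p_i)(1-\chi(r))K_{\omega_i}$. Since $g_\rho-g_0=O(r^2)$ near $p_i$, we have $DG_0=O(w)$ at scale $r$, and hence $DG_0=O(w_*)$. By Lemma~\ref{green}, $\Pi DG_0=-c\,\Phi(\omega)=0$. So $G_1=-P_0DG_0$ satisfies, with all derivatives,
\begin{equation}\label{G}
G_1=O(w_*),\qquad D(G_0+G_1)=O(\rho^{-1}w_*).
\end{equation}

Replace a neighbourhood of each $p_i$ by the corresponding part of $B_{\ell\omega_i}$. On the resulting manifold $X_\rho\sharp N\OCP$ define
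\[
\wg=\begin{cases}g_\rho+\ve^2(G_0+G_1)&\text{where }r\ge2\ell,\\
g_{\ell\omega_i}+\chi(r/\ell)(g_\rho-g_0+\ve^2G_1)&\text{where }r\le1.\end{cases}
\]
The two formulae agree on the overlap. Write $\wD=D_{\wg}$. We work at scale $s=(\ell^2+r^2)^{1/2}$, at which $\wg$ has uniformly bounded geometry, and we use the weights
\[
u=(\ell/s)^2,\qquad v_0=us^a,\qquad v=u\bigl((\ell/s)^a+s^a\bigr).
\]
They satisfy $u\le1$ and $u^2\le v\le Cu$. Where $r\ge\ell$, the weight $v_0$ is comparable to $\ve^2w_*$. By construction $\wg=g_{\ell\omega_i}$ for $r\le\ell$, and
\begin{align}
\wg-g_\rho&=O(u)&&\text{for }r\ge\ell,\label{out}\\
\wg-g_{\ell\omega_i}&=O(r^2+\ell^2r^{a-2})=O(r^a)&&\text{for }\ell\le r\le2.\label{in}
\end{align}

\begin{lemma}\label{err}
For every $k$, the norm of $W^+(\wg)$ in $vC^{k,\alpha}$ tends to $0$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Where $r\ge\ell^{3/4}$ we expand about $g_\rho$. Here $u^2/v\le(\ell/s)^{2-a}\le C\ve^{1/4}$. So \eqref{Q}, \eqref{neckerr} and \eqref{G} give
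\[
W^+(\wg)=W^+(g_\rho)+\ve^2D(G_0+G_1)+O(u^2)=O\bigl((\rho^2e^{-(\mu-\delta)\rho}+\rho^{-1/4})v\bigr).
\]
Where $\ell\le r\le\ell^{3/4}$ we expand about the ASD metric $g_{\ell\omega_i}$. By \eqref{in}, the ratio of $|W^+(\wg)|_k$ to $v$ is at most
\[
C(r^2+\ell^2r^{a-2})(r/\ell)^{2+a}\le C(\ell^{1-a/4}+\ell^{a/2}).
\]
Where $r\le\ell$ there is no error.
\end{proof}

\subsection{The main estimate}
\begin{propn}\label{main}
There are uniformly bounded linear maps $P:vC^{0,\alpha}\to uC^{2,\alpha}$ such that the norm of $\wD P-1$ on $vC^{0,\alpha}$ tends to $0$ as $\rho\to\infty$.
\end{propn}

\begin{proof}
Call a section of $E^2$ \emph{exterior} if it vanishes for $r\le\ell$ and is $O(v_0)$. An exterior section may be regarded as a section over the punctured join, and its image under $\Pi$ has size at most $C\ve^2$. If $k=O(u)$ is a section of $E^1$ over $B_{\ell\omega_i}$, then by \eqref{DD} and \eqref{in},
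\begin{equation}\label{ext}
\wD\bigl((1-\chi(r))k\bigr)-(1-\chi(r))D_{g_{\ell\omega_i}}k\quad\text{is exterior.}
\end{equation}
Let $f$ have norm $1$ in $vC^{0,\alpha}$. We construct $Pf$ in three linear steps.

\emph{Step 1: the summands.} Let $f_i$ be the part of $(1-\chi(r/\sqrt\ell))f$ near $p_i$. On its support $v\le C(\ell/s)^{2+a}$. By Lemma~\ref{burns}(i) there is $k_i=O(u)$ on $B_{\ell\omega_i}$ with $Dk_i=f_i$. Put $h'=\sum_i(1-\chi(r))k_i$. Since $v\le2v_0$ for $r\ge\sqrt\ell$, the section $f-\sum f_i$ is exterior. By \eqref{ext}, so is $f'=f-\wD h'$.

\emph{Step 2: the obstruction.} For $\eta\in\bigoplus\Lambda^+_{p_i}$ put $J(\eta)=\sum_i(1-\chi(r))j(\eta_i)$, using Lemma~\ref{burns}(ii) on each summand. For bounded $\eta$, the section $J(\eta)$ is $O(u)$, and $\wD J(\eta)$ is exterior by \eqref{ext}. In particular, near $p_i$,
\[
|\ell^{-2}\wD J(\eta)|_{g_\rho}\le Cr^{a-4},
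\]
which is integrable. As $\rho\to\infty$, the section $\ell^{-2}\wD J(\eta)$ converges pointwise on the punctured ball to $DG$, where $G=\dot K_{\eta_i}+O(1)$ is supported in $r\le2$. Dominated convergence and Lemma~\ref{green} give
\[
\ve^{-2}\,\Pi\wD J\longrightarrow-c\,d\Phi_\omega .
\]
The limit is onto. So for large $\rho$ we can choose $\eta$, bounded and linear in $f$, such that the exterior section $f''=f'-\wD J(\eta)$ satisfies $\Pi f''=0$.

\emph{Step 3: the join.} Write $\chi_\ell=\chi(r/\ell)$ and put $h''=\chi_\ell P_0f''$, which is $O(v_0)$. With $D=D_{g_\rho}$,
\[
\wD h''-f''=(\wD-D)h''+\chi_\ell(DP_0f''-f'')+[D,\chi_\ell]P_0f''-(1-\chi_\ell)f''.
\]
The first term is $O(uv_0)$ by \eqref{out}, and $uv_0/v\le\ell^a(\ell/s)^{2-2a}\le\ell^a$. The second is $O(\rho^{-1}v_0)$ by Lemma~\ref{neck}. The last two are $O(v_0)$ and are supported in $\ell\le r\le2\ell$, where $v_0\le C\ell^av$.

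Thus $Pf=h'+J(\eta)+h''$ is $O(u)$, and $\wD Pf-f=O(\rho^{-a}v)$.
\end{proof}

\section{Nonlinear theory}

\subsection{Perturbation to an exact solution}
The next statement serves for all our theorems.

\begin{propn}\label{ift}
Let $(M,g)$ have bounded geometry, and let $u,v$ be weights with $u\le A$, $u^2\le Av$ and $v\le Au$. Suppose that
\begin{enumerate}
\item[(i)] $W^+(g)\in vC^\infty$, with norm at most $\theta$ in $vC^{1,\alpha}$;
\item[(ii)] there is a linear map $P:vC^{0,\alpha}\to uC^{2,\alpha}$ with $\|P\|\le A$, such that $\|DP-1\|\le1/2$ on $vC^{0,\alpha}$.
\end{enumerate}
If $\theta\le\theta_0$, there is $h\in uC^\infty$, of norm at most $C\theta$ in $uC^{2,\alpha}$, such that $g_h$ is ASD. Moreover $D_{g_h}(uC^{2,\alpha})$ contains $C_c^\infty(E^2)$. The constants $\theta_0>0$ and $C$ depend only on $A$, on the bounds for the geometry, and on the variation of $u$ and $v$ over unit balls.
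\end{propn}

\begin{proof}
We first adjust $P$ so that the solution will be smooth. Patching local parametrices for the elliptic operator $L^*L$ gives a uniform pseudodifferential operator $\Gamma$ of order $-2$ with the following properties \cite{Shu}. Its kernel is supported within distance $1$ of the diagonal, and $\Sigma=1-L^*L\Gamma$ has a smooth kernel with all derivatives bounded. Thus $\Gamma:uC^{1,\alpha}\to uC^{3,\alpha}$ is bounded, and $\Sigma$ maps $uC^{1,\alpha}$ into $uC^\infty$.

Let $k$ be the trace-free part of $Pf$, and put $P'f=k-L\Gamma L^*k$. Then $P'f$ is trace-free and
\[
L^*P'f=\Sigma L^*k\in uC^\infty .
\]
The difference $P'f-Pf$ has the form $\phi g+\mathcal L_\xi g$. By \eqref{nat} and the bound $u\le A$, we get $\|DP'-DP\|\le C\theta$. So for small $\theta$ the operator $P''=P'(DP')^{-1}$ is a right inverse of $D$, of norm at most $C$.

The equation $F(P''f)=0$ reads $f=-W^+(g)-Q(P''f)$. By \eqref{Q} and the inequality $u^2\le Av$, the right-hand side is a contraction of the ball of radius $2\theta$ in $vC^{0,\alpha}$ when $\theta$ is small. Let $f$ be the fixed point and put $h=P''f$.

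The tensor $h$ is trace-free and small in $C^{2,\alpha}$, and it satisfies $F(h)=0$ and $L^*h\in uC^\infty$. This is a quasilinear system, and it is uniformly elliptic because $h$ is small. Interior Schauder estimates show that $h$ is smooth, with all derivatives bounded. Now read $F(h)-F(0)=-W^+(g)$ as a linear equation for $h$, whose coefficients have all derivatives bounded. Since $W^+(g)\in uC^\infty$, the same estimates give $h\in uC^\infty$.

Finally, $dF_h\circ P''$ differs from the identity of $vC^{0,\alpha}$ by at most $C\theta$, by \eqref{Q}. Hence it is invertible. Since $F(h)=0$, the operator $dF_h$ agrees with $D_{g_h}$ up to bounded bundle isomorphisms. This gives the last assertion.
\end{proof}

\subsection{Behaviour at the boundary}
The following lemma is not used later. It shows that our solutions can be put into the class of metrics considered in \cite{KS}.

\begin{lemma}\label{phg}
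An ASD $b$-metric $g$ becomes polyhomogeneous after a diffeomorphism and a conformal change. Both are exponentially asymptotic to the identity, and can be taken trivial on any given compact set.
\end{lemma}

\begin{proof}
Work on one end, and let $D$, $Q$ and $L$ refer to the limiting product metric $g_c$, which is ASD. Choose $\nu\in(0,\mu)$ non-critical for $L^*L$. Then $L^*L$ is invertible on the $e^{-\nu t}$-weighted H\"older spaces of the whole cylinder, so it has a bounded right inverse on those of $\{t\ge0\}$. After translating $t$, we may assume that $g-g_c$ is as small as we wish in $e^{-\nu t}C^{5,\alpha}$ on $\{t\ge-1\}$.

For a small vector field $\xi$, let $h(\xi)$ be the trace-free tensor such that $(\exp\xi)^*g$ is conformal to $g_c(1+h(\xi))$. The map $\xi\mapsto L^*h(\xi)$, from $e^{-\nu t}C^{3,\alpha}$ to $e^{-\nu t}C^{1,\alpha}$, is small at $0$ and has derivative close to $L^*L$. So it has a small zero, which lies in $e^{-\nu t}C^\infty$ on $\{t\ge1\}$ by ellipticity. After cutting off $\xi$ and the conformal factor, we have $g=g_c(1+h)$ with $L^*h=0$ for large $t$. There
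\[
\bigl(D^*D+(LL^*)^2\bigr)h=-D^*Q(h),
\]
and the operator on the left is elliptic and translation-invariant.

Suppose that, modulo $e^{-nt}C^\infty$, the tensor $h$ is a finite sum of terms $e^{-zt}t^mh_{z,m}(y)$ with $\operatorname{Re}z\ge\nu$. This is true for $n=\nu$. Since $Q$ is analytic, translation-invariant and at least quadratic, the right-hand side is such a sum modulo $e^{-(n+3\nu/4)t}C^\infty$. By the linear theory on the cylinder \cite[Chapter 5]{Me}, $h$ is such a sum modulo $e^{-(n+\nu/2)t}C^\infty$. Induction completes the proof.
\end{proof}

\section{The gluing theorem}

\subsection{Gluing ASD $b$-manifolds}
Recall from \S\ref{join} that $X_1$ and $X_2$ are arbitrary ASD $b$-manifolds, that $(X_\rho,g_\rho)$ is their join along $Y$, and that $H$ is the obstruction space \eqref{H}.

\begin{result}\label{A}
Let $N$ be any integer with $N\ge\dim H$, or more generally the size of any balanced configuration for $H$. For all large $\rho$, the manifold $X_\rho\sharp N\OCP$ carries an ASD $b$-metric $g$ with the following properties.
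\begin{enumerate}
\item[(i)] The summands are attached at points $p_i$ independent of $\rho$. Outside any fixed neighbourhood of these points, $\sup|g-g_\rho|\to0$ as $\rho\to\infty$.
\item[(ii)] On the ends of $X_\rho$ we have $g-g_\rho\in wC^\infty$.
\item[(iii)] The metric $g$ is unobstructed: $H(X_\rho\sharp N\OCP,w)=0$.
\end{enumerate}
\end{result}

\begin{proof}
By Proposition~\ref{config} there is a balanced configuration of size $N$. Construct $\wg$ as in \S\ref{lin}. By Lemma~\ref{err} and Proposition~\ref{main}, we may apply Proposition~\ref{ift} to $s^{-2}\wg$ for large $\rho$. Take $g=\wg(1+h)$, and undo the conformal change made at the start of \S\ref{lin}.

Away from the $p_i$ the weight $u$ is comparable to $\ve^2w$. So (i) and (ii) follow from \eqref{out} and the bounds on $h$. Part (iii) follows from the last assertions of Proposition~\ref{ift} and Lemma~\ref{fred}.
\end{proof}

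\subsubsection{Remark}
Take $Y$ and $X_2$ empty. Then every closed ASD manifold $M$ has an unobstructed ASD metric on $M\sharp N\OCP$ for all $N\ge\dim H^2(M)$. Fewer summands are often enough. For a Ricci-flat K3 surface or a flat torus, $H^2$ is the $5$-dimensional space of parallel sections \cite[\S8.2]{KS}, and three orthonormal parallel forms give a balanced configuration. For a sum of $m$ K3 surfaces this uses $3m$ summands, where the special argument of \cite{DF} needs only $2m+1$.

\subsection{A rapidly decaying ASD space}
Fix $\tau>2$ and $\kappa>0$ with $\tau+3\kappa<3$, such that $\tau$ and $\tau+3\kappa$ are non-critical for the round cylinder.

\begin{propn}\label{Z}
There is an ASD metric $g_Z$ on $Z=\RE^4\sharp3\OCP$ with the following properties. The space $Z$ is the union of a compact core and the region $\{r\ge1\}\subset\RE^4$, on which
\[
g_Z=g_0+z,\qquad z=O(r^{-\tau-3\kappa}),\qquad|z|\le1/2.
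\]
The operator $D$ has a bounded right inverse $P_Z:r^{-\tau}C^{0,\alpha}\to r^{-\tau}C^{2,\alpha}$. Here $r$ is extended over the core as a smooth function with values in $(0,1]$, and all norms are taken at scale $r$.
\end{propn}

\begin{proof}
Regard $\RE^4$ conformally as a $b$-manifold, with $t=\log r$ and $w=r^{-\tau-3\kappa}$ near infinity. An element $\psi$ of $H(\RE^4,w)$ satisfies $|\psi|_{g_0}\le Cr^{\tau+3\kappa-2}$ for large $r$, so it grows sublinearly. It solves the homogeneous constant-coefficient elliptic equation $DD^*\psi=0$. Hence it is a polynomial, and therefore constant.

An orthonormal basis of $\Lambda^+$, placed at three distinct points, is thus a balanced configuration. Apply Theorem~\ref{A} with $Y$ and $X_2$ empty, return to the Euclidean conformal scale, and apply a homothety. This gives $g_Z$. Finally $H(Z,r^{-\tau})\subset H(Z,w)=0$, so Lemma~\ref{fred} provides $P_Z$.
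\end{proof}

\section{Existence of ASD metrics on arbitrary $4$-manifolds}

We now drop the assumption that the given metric is ASD.

\begin{result}\label{B}
Let $(M,g)$ be an oriented $4$-manifold of bounded geometry, compact or not, and let $0<\eta\le1$. There is $d_0>0$, depending only on $\eta$ and on the bounds for the geometry, with the following property. Let $d<d_0$, and let $S$ be a maximal $10d$-separated subset of $M$. Then the connected sum of $M$ with a copy of $3\OCP$ at each point of $S$ carries a complete ASD metric $g'$ of bounded geometry, such that
\[
|g'-g|\le\eta\quad\text{outside the balls }B(p,\eta d),\ p\in S.
\]
The pieces which replace these balls have diameter at most $C\eta d$, with $C$ universal. If $M$ is closed, then $g'$ is unobstructed.
\end{result}

In particular, every closed oriented Riemannian $4$-manifold is a Gromov--Hausdorff limit of closed ASD manifolds.

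\begin{result}\label{C}
There is a universal constant $C$ with the following property. If $(M,g)$ is a closed connected oriented $4$-manifold with $|\sec|\le1$ and $\operatorname{inj}\ge1$, then $M\sharp N\OCP$ carries an unobstructed ASD metric for every $N\ge C\Vol(M,g)$.
\end{result}

\begin{result}\label{D}
Let $(X,g)$ be a $b$-manifold with $W^+(g)=0$ outside a compact set, and let $\delta,\eta>0$. For some $N$, the manifold $X\sharp N\OCP$ carries an ASD $b$-metric $g'$ such that $g'-g\in e^{-\delta t}C^\infty$ on the ends and $H(X\sharp N\OCP,e^{-\delta t})=0$. Moreover $|g'-g|\le\eta$ outside finitely many disjoint balls of radius at most $\eta$.
\end{result}

\subsection{The approximate solution}\label{net}
Let $(M,g)$ have bounded geometry. Let $\varphi\ge0$ be a Lipschitz function which is bounded on the support of $W^+(g)$. For Theorem~\ref{B} we shall take $\varphi=0$.

We use three parameters, chosen in this order: $R\ge11$ large, $\ve$ small, and $d$ small. The letters $\ell$, $s$, $u$, $v$ and $\wg$ are now given new meanings. Put
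\[
\ell=\ve e^{-\varphi},\qquad g_d=d^{-2}g,
\]
and measure distances with $g_d$. Take $d\le R^{-1}$ so small that $g_d$ has injectivity radius greater than $3R$, that in normal coordinates $g_d$ is within a factor $2$ of $g_0$ on balls of radius $3R$, that $\ell$ varies by at most a factor $2$ on such balls, and that
\begin{equation}\label{dsmall}
d^2\le\ell^{\tau+3\kappa}\quad\text{on the support of }W^+(g).
\end{equation}
In normal coordinates, $g_d-g_0=O(d^2r^2)$ at scale $r$ for $r\le3R$.

Let $S_\infty$ be a maximal $10$-separated set, and let $S\subset S_\infty$ be any subset. In \S\S\ref{net}--\ref{locinv} the constants depend only on the bounds for the geometry of $g$. In particular they do not depend on $R$, $\ve$, $d$ or $S$.

For $p\in S_\infty$ let $r_p$ be the distance from $p$, and put $\ell_p=\ell(p)$. For $p\in S$ let $Z_p$ be $Z$ with lengths multiplied by $\ell_p$. Identify its Euclidean coordinates with oriented normal coordinates at $p$, and let $r_p$ denote also its radius function. The metric of $Z_p$ is $g_p=g_0+z_p$ for $r_p\ge\ell_p$, with $z_p=O((\ell_p/r_p)^{\tau+3\kappa})$.

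For each $p\in S$, replace $B(p,\ell_p)$ by the core of $Z_p$. Define $\wg$ to be $g_p$ on this core, to be
\[
\wg=g_0+\chi(r_p/\ell_p)(g_d-g_0)+(1-\chi(r_p))z_p\qquad\text{for }\ell_p\le r_p\le2,
\]
and to be $g_d$ elsewhere. Write $\wD=D_{\wg}$.

Let $s=r_p$ where $r_p\le1$ with $p\in S$. Extend $s$ by a fixed smooth function of $r_p$ with values in $[1,2]$, so that $s=2$ outside the sets $\{r_p\le3\}$. At scale $s$ the metric $\wg$ has uniformly bounded geometry. Put $\ell=\ell_p$ on the core of $Z_p$, and define
\[
m=\ell^{\tau+2\kappa},\qquad v=ms^{-\tau},\qquad u=\ell^{-\kappa}v.
\]
Since $\ell\le Cs$, we have $u\le C\ve^\kappa$, $u^2\le Cv$ and $v\le\ve^\kappa u$.

\begin{lemma}\label{neterr}
We have $W^+(\wg)=O(\ve^\kappa v)$, with all derivatives.
\end{lemma}

\begin{proof}
We show that $W^+(\wg)=O(\ell^{\tau+3\kappa}s^{-\tau})$. On the cores it vanishes. The tensor $W^+(g_d)$ is $O(d^2)$, so it satisfies the bound by \eqref{dsmall}.

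On $\{\ell_p\le r_p\le2\}$ apply \eqref{cross} with background $g_0$, taking
\[
h=\chi(r_p/\ell_p)(g_d-g_0)=O(r_p^2),\qquad h'=(1-\chi(r_p))z_p.
\]
The term $F(h)$ equals $W^+(g_d)$ for $r_p\ge2\ell_p$, and is $O(\ell_p^2)$ for $r_p\le2\ell_p$. The term $F(h')$ vanishes for $r_p\le1$, and is $O(\ell_p^{\tau+3\kappa})$ for $r_p\ge1$. The cross term is $O(\ell_p^{\tau+3\kappa}r_p^{2-\tau-3\kappa})$. Since $3\kappa<2$, each of these satisfies the bound.
\end{proof}

\subsection{A local right inverse}\label{locinv}
Choose a partition of unity $\{\beta_p\}_{p\in S_\infty}$ on $M$ with uniformly bounded derivatives, such that $\beta_p$ is supported in $B(p,11)$ and equals $1$ on $B(p,2)$. These functions extend as constants over the cores. Put $\beta=\sum_{p\in S}\beta_p$.

\begin{propn}\label{local}
There is a linear map $P_1:vC^{0,\alpha}\to vC^{2,\alpha}$ of norm at most $CR^4$, which enlarges supports by at most $3R$, such that
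\[
\|\wD P_1f-\beta f\|\le C\bigl(R^{2-\tau}+R^4\ve^\tau+R^6d^2\bigr)\|f\|\qquad\text{in }vC^{0,\alpha}.
\]
\end{propn}

\begin{proof}
Let $\|f\|=1$ and $p\in S$. The section $\beta_pf$ vanishes on $\{r_q\le2\}$ for $q\ne p$, so we may regard it as a section over $Z_p$. There it is $O(m(p)r_p^{-\tau})$ at scale $r_p$. The norm of $P_Z$ is unaffected by rescaling $Z$. So we obtain $k_p=O(m(p)r_p^{-\tau})$ with $D_{g_p}k_p=\beta_pf$. Put
\[
k_p'=(1-\chi(r_p/R))k_p,\qquad\pi_p=\prod_{q\in S\setminus\{p\}}\chi(r_q/\ell_q),\qquad P_1f=\sum_{p\in S}\pi_pk_p'.
\]
At any point at most $CR^4$ terms are non-zero. For these terms $m(p)$ is comparable to $m$, and $s\le Cr_p$. So each term is $O(v)$ at scale $s$. This gives the statements about the norm and the support.

Write $D_{g_p}k_p'=\beta_pf+e_p$. Then
\[
\wD(\pi_pk_p')-\beta_pf=\pi_pe_p+[D_{g_p},\pi_p]k_p'+(\wD-D_{g_p})(\pi_pk'_p).
\]

The section $e_p$ is supported in $R\le r_p\le2R$, and is $O(mR^{-\tau})$ at scale $r_p$. It is a section of $E^2$ and $s\le2$, so at scale $s$ it is $O(mR^{-\tau-2})$. The first term is therefore $O(R^{-\tau-2}v)$.

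The second term is supported in the annuli $\ell_q\le r_q\le2\ell_q$ with $q\ne p$. There $k_p'=O(m)$, and $m=s^\tau v\le C\ve^\tau v$. So this term is $O(\ve^\tau v)$.

For the third term we use \eqref{DD}. On the support of $\pi_pk_p'$ we have $\wg-g_p=O(d^2R^2+\ve^\tau)$, apart from an extra term $O((\ell_q/s)^\tau)$ on each set $\{\ell_q\le r_q\le2\}$ with $q\in S\setminus\{p\}$. On those sets $k_p'=O(m)$, and $m(\ell_q/s)^\tau\le\ve^\tau v$. So the third term is $O((d^2R^2+\ve^\tau)v)$.

Summing over the $CR^4$ relevant points $p$ proves the estimate.
\end{proof}

\subsubsection{Choice of parameters}\label{choice}
Since $\tau>2$, we can choose $R$, then $\ve$, then $d$, so that for every $S$
\begin{equation}\label{quarter}
\|\wD P_1f-\beta f\|_{vC^{0,\alpha}}\le\tfrac14\|f\|_{vC^{0,\alpha}},\qquad\|P_1f\|_{uC^{2,\alpha}}\le\tfrac12\|f\|_{vC^{0,\alpha}}.
\end{equation}
The second inequality uses $v\le\ve^\kappa u$. By Lemma~\ref{neterr}, we may also assume that hypothesis (i) of Proposition~\ref{ift} holds for $s^{-2}\wg$, with $\theta=C\ve^\kappa\le\theta_0$. Here $\theta_0$ corresponds to a fixed $A\ge1$ for which the inequalities between $u$ and $v$ hold.

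Outside the balls $B(p,\eta)$ we have $|\wg-g_d|\le C(\ve/\eta)^\tau$ once $2\ve<\eta$. A correction $h$ given by Proposition~\ref{ift} satisfies $|h|\le C\ve^\kappa$. So, taking $\ve$ small in terms of $\eta$, we ensure that
\[
g'=d^2\,\wg(1+h)
\]
satisfies $|g'-g|\le\eta$ outside these balls, whose $g$-radius is $\eta d$. The piece $\{r_p\le\eta\}$ is uniformly bi-Lipschitz to the corresponding part of $Z_p$, so its $g'$-diameter is at most $C\eta d$.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\varphi=0$ and $S=S_\infty$, so that $\beta=1$. By \eqref{quarter}, Proposition~\ref{ift} applies with $P=P_1$ and gives the ASD metric $g'$. The conditions imposed on $R$, $\ve$ and $d$ involve only $\eta$ and the bounds for the geometry, and they hold for all sufficiently small $d$. The metric $g'$ has bounded geometry, because $s$ is bounded below and $h$ has bounded derivatives. If $M$ is closed, then $g'$ is unobstructed by the last assertions of Proposition~\ref{ift} and Lemma~\ref{fred}.
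\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Run the Ricci flow for a short universal time. This gives a metric between $g/2$ and $2g$, with universal bounds on all derivatives of the curvature \cite{Shi}. Its unit balls have volume bounded below, so its injectivity radius has a universal lower bound \cite{CGT}.

Apply Theorem~\ref{B} to this metric, with $\eta=1$ and a universal value of $d$. The balls of radius $5d$ about the points of $S$ are disjoint, so $3|S|\le C\Vol(M,g)$ for a universal $C$. The ASD metric on $M\sharp3|S|\OCP$ is unobstructed. Theorem~\ref{A}, with $H=0$, now allows us to add any number of further summands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We may assume $\eta\le1$. Extend $t$ to a smooth non-negative function on $X$. Increasing $\delta$ strengthens the conclusion, so we may assume that both $\delta$ and $\delta'=\delta(\tau+2\kappa)/(\tau+\kappa)$ give admissible weights. Take $\varphi=\delta t/(\tau+\kappa)$. Then $m$ is a constant multiple of $e^{-\delta't}$, and $us^\tau$ is a constant multiple of $e^{-\delta t}$.

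Fix $R$, $\ve$ and $d$ as in \S\ref{choice}, and let
\[
S=\{p\in S_\infty:t(p)\le3T\}.
\]
This set is finite. We claim that hypothesis (ii) of Proposition~\ref{ift} holds for large $T$. Constants $C'$ may depend on $R$, $\ve$, $d$ and $(X,g)$, but not on $T$. We take $T$ so large that $\beta=1$ on $\{t\le2T\}$.

Let $f$ have norm $1$ in $vC^{0,\alpha}$. The section $(1-\beta)f$ is supported in $\{t\ge2T\}$ and vanishes on $\{r_q\le2\}$ for all $q\in S$. It is therefore a section over $X$, of size $O(C'm)$. Let $P_X$ be given by Lemma~\ref{fred} for the weight $e^{-\delta't}$, and put
\[
k=\chi(t-T)\,P_X\bigl((1-\beta)f\bigr)=O(C'm).
\]
For large $T$, the finitely many compactly supported sections in that lemma vanish on $\{t\ge T\}$. Hence $D_gk=(1-\beta)f+f_*$, where $f_*=O(C'm)$ is supported in $\{T+1\le t\le T+2\}$.

Let $\pi=\prod_{q\in S}\chi(r_q/\ell_q)$. The difference $\wg-g_d$ and the derivatives of $\pi$ are supported in the sets $\{r_q\le2\}$, where they are $O((\ell_q/s)^\tau)$ for $r_q\geq\ell_q$. So by \eqref{DD},
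\[
\wD(\pi k)=(1-\beta)f+\pi f_*+e,\qquad e=O(C'\ell^\tau v).
\]
The section $e$ is supported in $\{t\ge T\}$, so its norm in $vC^{0,\alpha}$ tends to $0$ as $T\to\infty$.

We remove $\pi f_*$ by iterating $P_1$. Put $E=1-\wD P_1$, and choose $n$, independent of $T$ and $f$, with $4^{-n}\|\pi f_*\|\le1/8$. Each application of $E$ or $P_1$ enlarges supports by at most $3R$. So for large $T$ the sections $E^i(\pi f_*)$ with $i\le n$, and the section
\[
k_*=P_1\sum_{i<n}E^i(\pi f_*),
\]
are supported in $\{T/2\le t\le2T\}$. There $\beta=1$, so \eqref{quarter} gives $\|E^i(\pi f_*)\|\le4^{-i}\|\pi f_*\|$. Also $\wD k_*=\pi f_*-E^n(\pi f_*)$.

Define $Pf=P_1f+\pi k-k_*$. Then
\[
\wD Pf-f=(\wD P_1f-\beta f)+e+E^n(\pi f_*),
\]
which has norm at most $1/2$ for large $T$. The section $\pi k-k_*$ is $O(C'v)$ and is supported in $\{t\ge T/2\}$. On that set $v/u=\ell^\kappa$ tends uniformly to $0$ as $T\to\infty$. So for large $T$ the map $P:vC^{0,\alpha}\to uC^{2,\alpha}$ has norm at most $1$. This proves the claim.

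Proposition~\ref{ift} now gives the ASD metric $g'$. Far out on the ends, $g'=g(1+h)$ with $h\in uC^\infty=e^{-\delta t}C^\infty$. The obstruction space vanishes by Lemma~\ref{fred}, and the bound on $|g'-g|$ was arranged in \S\ref{choice}.
\end{proof}

\subsubsection{Remark}
Theorem~\ref{C} is optimal up to the value of $C$. A closed ASD manifold has non-positive signature, so $k\CX P^2$ needs at least $k$ summands. Arranged as a chain, $k\CX P^2$ has a metric with $|\sec|\le1$, $\operatorname{inj}\ge1$ and volume at most a constant times $k$.

\subsubsection{Remark}
Let $X$ be any compact oriented $4$-manifold, with a metric of constant curvature on each boundary component. The product metric on the ends is conformally flat, so Theorem~\ref{D} realizes these boundary metrics on some $X\sharp N\OCP$. Constant curvature is also necessary \cite[\S4.2]{KS}. For spherical ends a conformal change gives, for every finite subgroup of $SO_4$ acting freely on $S^3$, ASD metrics which are asymptotically locally Euclidean to any prescribed order.

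\end{document}
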